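# Logarithmic Fluctuations, Frozen Moments and Escaping Peaks for the Fractional Stochastic Heat Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical long-time size of the solution to the fractional parabolic Anderson model of order $a\in\,]1,2[$ on $\mathbb R$, driven by space-time white noise. For flat initial data, $\log u(t,x)$ has mean $\gamma t+O(\log^2t)$, where $\gamma<0$, and standard deviation $O(\log t)$. The fluctuation exponent is therefore $0$, and the equation is not in the KPZ class. For compactly supported initial data the same estimates hold for the total mass, which escapes from the origin faster than any power of $t$. The Lyapunov exponent of order $p$ equals $p\gamma$ if and only if $p\le 1/(1+a)$. As a consequence, $\gamma$ is discontinuous at $a=2$, and we compute the jump. The results on fluctuations, moments and escape also hold for arbitrarily small perturbations of the Laplacian by jumps with a polynomial tail.

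**MSC 2020 subject classifications:** Primary 60H15. Secondary 60K37, 82B44, 35R60.

**Keywords:** fractional stochastic heat equation, parabolic Anderson model, intermittency, KPZ universality, long-range directed polymers.

## 1 Introduction

This paper concerns the long-time behavior of the equation

$$
\begin{cases}\left(\dfrac{\partial}{\partial t}-\mathcal L\right)u(t,x)=\lambda\,u(t,x)\,\dot W(t,x),& t>0,\ x\in\mathbb R,\\ u(0,\cdot)=\mu,\end{cases}\tag{1.1}
$$

where $\dot W$ is space-time white noise, $\lambda>0$ and $\mu$ is a nonnegative measure. The main example is the fractional operator $\mathcal L={}_xD^a_\delta$ of order $a\in\,]1,2[$ and skewness $|\delta|<2-a$.

Much is known about the moments of order $p\ge2$. Foondun and Khoshnevisan [17] proved weak intermittency, and Conus and Khoshnevisan [14] introduced growth indices to locate the high peaks. Chen and Dalang [7] allowed measure-valued initial data and showed that, for ${}_xD^a_\delta$, the region where the moments are large expands exponentially fast. See [10, 25] for later developments. These moments are carried by exponentially rare events. They do not determine how large a typical solution is, or where its peaks are.

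For $a=2$, the typical behavior is understood. There $\log u$ solves the KPZ equation, with fluctuations of order $t^{1/3}$ on the spatial scale $t^{2/3}$ [1, 2]. For $a<2$, equation (1.1) is the continuum limit [4] of the long-range directed polymer of Comets [11]. The earlier work closest to ours is that of Wei [26] on this discrete model. He proved that the free energy is negative and that the endpoint is localized. In a Gaussian environment, he also proved that a polymer of length $N$ travels a distance at least $cN/\log^2N$. Dissipation of the total mass for nonlinear equations is studied in [6]. We know of no earlier result that identifies the fluctuation exponent or the wandering exponent for (1.1) with $a<2$, or for the long-range polymer in strong disorder.

We identify both. Let $Y_t$ denote $u(t,x)$ if $\mu$ is flat, and the total mass $\int u(t,x)\,dx$ if $\mu$ has compact support. Theorem 3.1 states that for some $\gamma<0$,

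$$
\mathbb E\log Y_t=\gamma t+O(\log^2t),\qquad \operatorname{Var}(\log Y_t)=O(\log^2t).
$$

Theorem 3.3 states that, for compactly supported data, the fraction of the mass in $[-t^N,t^N]$ tends to zero for every $N$. Thus the KPZ exponents $1/3$ and $2/3$ are replaced by $0$ and $\infty$.

Intermittency also takes a different form. Define the *Lyapunov exponent of order* $p\in\mathbb R$ by

$$
m_p:=\lim_{t\to\infty}\frac1t\log\mathbb E\,Y_t^p .\tag{1.2}
$$

When $a=2$, the function $m_p/p$ is strictly increasing on all of $]0,\infty[$, by Das and Tsai [15] and Ghosal and Lin [18]. Theorem 3.2 shows that for $a<2$ it is constant up to

$$
p_c:=\frac1{1+a},
$$

and strictly increasing afterwards. Such freezing, together with a logarithmic delay, is familiar from branching Brownian motion and polymers on trees [3, 16]. Here it occurs on the line.

The value $p_c$ has a simple explanation. A jump of length $R$ costs a factor $R^{-1-a}$ and gives access to $R$ nearly independent environments. An event of probability $\theta$ can therefore be made typical at the price $\theta^{1+a}$. This suggests that $Y_t$ is typically of size $(\mathbb E\,Y_t^{p_c})^{1/p_c}$. The difficulty is that the favorable event may itself occupy a huge region of space, which raises the price by a huge factor. We resolve this by locating a piece of the Feynman–Kac path that lies between two jumps, each at least as large as every jump inside it. For such a piece, the powers of the spatial scale cancel exactly at $p=p_c$.

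Several tools come from elsewhere. Submultiplicative fractional moments appear in Comets and Vargas [13]. The change of measure in Lemma 4.9 is that of Lacoin [21] and Wei [26], and Lemma 5.4 is a version of the localization argument of [5, 12]. Lemma 4.6 is in the spirit of the Hammersley–Welsh decomposition [19]. Restarting from high peaks, as in Section 5, is related to the method of Junk and Lacoin [20]. We rely on a convexity theorem of W.-K. Chen [9], which has been used for variance and negative-moment bounds in [22, 24]. The finite-dimensional approximation in Lemma 4.1 is that of Gaussian multiplicative chaos; see [23].

Section 2 fixes the hypotheses and notation, and Section 3 states the results. Section 4 proves the upper bounds on fluctuations. Section 5 treats the intermittency threshold, the peaks and the logarithmic delay. Section 6 treats the limit $a\uparrow2$.

## 2 Preliminaries and notation

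Write $\langle x\rangle=1+|x|$ and $I_k=[k,k+1[$ for $k\in\mathbb Z$. The total mass of a measure $\nu$ is $|\nu|$, and $\mathcal P$ is the set of probability measures on $I_0$. For a positive random variable $Y$, set
$$\|Y\|_p=(\mathbb E\,Y^p)^{1/p}\quad(p\ne0),\qquad \|Y\|_0=\exp\mathbb E\log Y.$$
The positive constants $c,C$ may change from line to line, and $A\asymp B$ means $cB\le A\le CB$. The filtration of the noise is $(\mathcal F_t)$.

**Hypothesis (H).** The Green function $G(t,\cdot)$ of $\partial_t-\mathcal L$ is the density at time $t$ of a centered Lévy process $X$. It is positive and continuous, and there are $a>1$ and $b\in\,]0,1[$ such that

$$
\begin{aligned}
G(t,x)&\le Ct^{-b}\langle x\rangle^{-1-a}, && 0<t\le2, &&\text{(H1)}\\
G(t,x)&\le C|x|^{-1-a}, && 0<t\le 2,\ |x|\ge1, &&\text{(H2)}\\
G(t,x)&\ge c\,\langle x\rangle^{-1-a}, && 1\le t\le2. &&\text{(H3)}
\end{aligned}
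$$

By convolution, (H1) and (H3) extend to $t\le T$, with constants depending on $T$.

**Example 2.1.** (a) Let $\mathcal L={}_xD^a_\delta$, the operator with symbol $-|\xi|^ae^{-i\delta\pi\operatorname{sgn}(\xi)/2}$, where $1<a<2$ and $|\delta|<2-a$. By [7, Lemmas 4.1 and 5.1], $G(t,x)\asymp t\,(t^{1/a}+|x|)^{-1-a}$. Hence (H) holds with $b=1/a$.

(b) Let $\mathcal Lf=f''+\varepsilon(\Theta*f-f)$, where $\Theta(x)=\frac a2\langle x\rangle^{-1-a}$, and $\varepsilon>0$ and $a>1$ are arbitrary. If $H_t$ is the heat kernel, then
$$G(t,\cdot)=e^{-\varepsilon t}\sum_{n\ge0}\frac{(\varepsilon t)^n}{n!}H_t*\Theta^{*n}.$$
Since $\Theta*\Theta\le C\Theta$ and $H_t*\Theta\asymp\Theta$ for $t\le2$, (H) holds with $b=1/2$.

The solution of (1.1) is $u(t,y)=\int\mu(dx)Z(0,x;t,y)$, where $Z$ is given by the Wiener chaos expansion

$$
Z(s,x;t,y)=\sum_{n\ge0}\lambda^n\int_{s<r_1<\dots<r_n<t}\int_{\mathbb R^n}f_n(r,z)\prod_{i=1}^nW(dr_i,dz_i),\tag{2.1}
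$$
$$
f_n(r,z)=\prod_{i=0}^nG(r_{i+1}-r_i,z_{i+1}-z_i),\qquad (r_0,z_0)=(s,x),\quad(r_{n+1},z_{n+1})=(t,y).
$$

Convergence is checked in Lemma 4.1. We use jointly measurable versions throughout.

We regard $Z_{s,t}=Z(s,\cdot\,;t,\cdot)$ as an integral kernel, acting on measures written to its left and on functions written to its right. The following facts are standard consequences of (2.1). The law of $Z$ is invariant under translations in space and time. Kernels over disjoint time intervals are independent, and $Z_{s,t}=Z_{s,r}Z_{r,t}$. Finally, reversing space and time gives

$$
\big(Z(0,x;t,y)\big)_{x,y}\overset{d}{=}\big(Z(0,-y;t,-x)\big)_{x,y}.\tag{2.2}
$$

We consider two kinds of initial data.

- **Case (A).** The measure $\mu$ is finite, nonzero and compactly supported, and $Y_t:=\int u(t,y)\,dy$. We take the continuous version of this martingale, and write $\pi_t(dy)=u(t,y)\,dy/Y_t$.
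- **Case (B).** We have $\mu(dx)=f(x)\,dx$ with $0<\inf f\le\sup f<\infty$, and $Y_t:=u(t,x)$ for a fixed $x\in\mathbb R$.

## 3 Main results

In Theorems 3.1–3.3 we assume (H), and $\lambda>0$ is arbitrary.

### 3.1 Decay and fluctuations

**Theorem 3.1 (Logarithmic fluctuations).** *There is $\gamma<0$, depending only on $\mathcal L$ and $\lambda$, such that the following hold in cases (A) and (B).*

1. *For all $t\ge2$,*
$$-C\log^2t\le\mathbb E\log Y_t-\gamma t\le C,\qquad \operatorname{Var}(\log Y_t)\le C\log^2t .$$
2. *Every interval $[T,2T]$, $T\ge2$, contains a time $t$ at which these bounds hold with $\log t$ in place of $\log^2t$.*
3. *In case (A), almost surely, $\log Y_t=\gamma t+O(\log^2t)$ as $t\to\infty$.*
4. *A logarithmic delay is present:*
$$\limsup_{t\to\infty}\frac{\gamma t-\mathbb E\log Y_t}{\log t}\ge1+a .$$

In Example 2.1(b), the process $X$ can have any prescribed finite number of moments, and $\varepsilon$ can be as small as we like. The failure of KPZ scaling therefore does not require anomalous diffusion.

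### 3.2 Intermittency and the location of the peaks

**Theorem 3.2 (Intermittency threshold).** *The limit (1.2) exists for all $p\in\mathbb R$, and it is the same for all initial data in cases (A) and (B). We have $m_p=p\gamma$ for all $p\le p_c$. The function $p\mapsto m_p/p$ is strictly increasing on $[p_c,\infty[$.*

**Theorem 3.3 (Escape of the peaks).** *In case (A), for every $N>0$,*
$$\sup_{k\in\mathbb Z}\mathbb E\,\pi_t(I_k)=O(t^{-N})\qquad\text{as }t\to\infty.\tag{3.1}$$
*In particular, $\pi_t([-t^N,t^N])\to0$ in probability for every $N$. On the other hand,*
$$\liminf_{R\to\infty}\frac1R\sum_{n=1}^R\mathbb E\max_k\pi_n(I_k)>0.\tag{3.2}$$

Thus a single peak of unit width carries, on average, a positive fraction of the mass, and such peaks lie at a superpolynomial distance from the origin.

### 3.3 Discontinuity at $a=2$

For $\mathcal L=\partial_x^2$, the almost sure exponent is $-\lambda^4/48$; see [1]. The fractional exponents converge to a different value.

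**Theorem 3.4.** *Let $\gamma(a)$ be the constant of Theorem 3.1 for $\mathcal L=-(-\Delta)^{a/2}$. Then*
$$\lim_{a\uparrow2}\gamma(a)=-\frac{\lambda^4}{54}.$$

**Remark 3.5.** We do not know whether the delay is $O(\log t)$ at all times, or whether the variance stays bounded. The exact rate of escape in Theorem 3.3 also remains open. Our proofs use the linearity of (1.1), so they do not cover the nonlinear coefficients allowed in [7].

## 4 Proof of Theorem 3.1 (1)–(3)

### 4.1 Restricted kernels and Gaussian convexity

Let $\mathbf Q$ be the law of the bridge of $X$ from $(s,x)$ to $(t,y)$, multiplied by $G(t-s,y-x)$. Then $f_n(r,\cdot)$ is the density of $(X_{r_1},\dots,X_{r_n})$ under $\mathbf Q$.

For a measurable set $F$ of paths, let $f_n^F\le f_n$ be the corresponding density under $\mathbf Q(\cdot\cap F)$. Define $Z^F$ by (2.1) with $f_n^F$ in place of $f_n$. Then $Z^F$ is additive in $F$ and has mean $\mathbf Q(F)$. If the paths in $F$ stay in an interval $I$, then $Z^F$ depends only on the noise in $[s,t]\times I$.

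For bounded, compactly supported $\varphi$, set $\mathcal E_\varphi=\exp(W(\varphi)-\frac12\int\varphi^2)$.

**Lemma 4.1.** *We have $0\le Z^F\le Z$ and*
$$\mathbb E[Z^F\mathcal E_\varphi]=\int_F\exp\Big(\lambda\int_s^t\varphi(r,X_r)\,dr\Big)d\mathbf Q.\tag{4.1}$$
*If $1\le t-s\le T$ and $p\ge1$, then $\|Z(s,x;t,y)\|_p\le C_{p,T}\,G(t-s,y-x)$.*

*Proof.* Take $s=x=0$ and $t\le T$. Since $\prod_i\langle z_{i+1}-z_i\rangle\ge\langle y\rangle$, (H1) gives
$$f_n\le C^{n+1}\langle y\rangle^{-1-a}\prod_{i=0}^n(r_{i+1}-r_i)^{-b}.$$
Also $\int f_n\,dz=G(t,y)$. By the Dirichlet integral,
$$\iint f_n^2\,dz\,dr\le\frac{C^{n+1}\,t^{-b}}{\Gamma((n+1)(1-b))}\,\langle y\rangle^{-1-a}\,G(t,y).$$
By hypercontractivity, the $L^p$ norm of the $n$-th chaos is at most $(p-1)^{n/2}$ times its $L^2$ norm when $p\ge2$. Hence the series converge in every $L^p$, and (H3) gives the moment bound.

Expanding the exponential proves (4.1). Now let $(e_i)$ be an orthonormal basis of $L^2(\mathbb R_+\times\mathbb R)$ consisting of bounded, compactly supported functions. Put $\xi_i=W(e_i)$ and $\ell_i=\lambda\int_s^te_i(r,X_r)\,dr$. Then
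$$\mathbb E[Z^F\mid\xi_1,\dots,\xi_N]=\int_F\exp\sum_{i\le N}\big(\ell_i\xi_i-\tfrac12\ell_i^2\big)\,d\mathbf Q.\tag{4.2}$$
Indeed, by (4.1) both sides have the same expectation against $\mathcal E_\varphi$ for all $\varphi$ in the span of $e_1,\dots,e_N$. Letting $N\to\infty$ gives $Z^F\ge0$. The same applies to the complement of $F$. ∎

We use the following result of W.-K. Chen [9, Theorem 1]. *If $\xi$ is a standard Gaussian vector, $\Psi$ is convex, and $\mathbb Ee^{p\Psi(\xi)}<\infty$ for all $p>0$, then $p\mapsto\log\|e^{\Psi(\xi)}\|_p$ is convex on $\mathbb R$.*

**Lemma 4.2.** *Let $1\le t-s\le T$ and $Y=\int Z(s,x;t,y)\,\nu(dx,dy)$, where $\nu$ is a deterministic nonnegative measure and $0<\mathbb EY<\infty$. Then $Y>0$ a.s., and $\Phi_Y(p):=\log\|Y\|_p$ is convex on $\mathbb R$. Moreover, uniformly in $\nu$,*
$$|\Phi_Y(p)-\log\mathbb EY|\le C_{p,T},\qquad \mathbb P(Y\ge\tfrac12\mathbb EY)\ge c_T .$$

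*Proof.* Let $Y_N=\mathbb E[Y\mid\xi_1,\dots,\xi_N]$. By (4.2), $\log Y_N$ is a convex Lipschitz function of $\xi_1,\dots,\xi_N$. So $\Phi_{Y_N}$ is convex and nondecreasing, and $\Phi_{Y_N}(1)=\log\mathbb EY$.

For $p\ge1$, Lemma 4.1 and Minkowski's inequality give $\Phi_{Y_N}(p)\le\log\mathbb EY+C_{p,T}$. For $p<1$, convexity then gives $\Phi_{Y_N}(p)\ge\log\mathbb EY-(1-p)C_{2,T}$. All positive and negative moments of $Y_N$ are thus bounded in $N$. Hence $Y>0$ a.s. and $\Phi_{Y_N}\to\Phi_Y$ pointwise. The last assertion is the Paley–Zygmund inequality. ∎

### 4.2 Fractional moments

Let $U_t=|\delta_0Z_{0,t}|$. Given $\mathcal F_t$, the ratio $U_{t+s}/U_t$ is an average of random variables distributed as $U_s$. By Jensen's inequality, $\log\|U_t\|_p$ is superadditive in $t$ for $0\le p\le1$ and subadditive for $p\ge1$. It is locally bounded, by Lemma 4.2 and the martingale property.

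We may therefore define $m_p=\lim t^{-1}\log\mathbb EU_t^p$ for $p>0$. This agrees with (1.2) by (4.4) below. We have
$$\mathbb EU_t^p\le e^{m_pt},\qquad 0<p\le1.\tag{4.3}$$
We now *define*
$$\gamma:=\frac{m_{p_c}}{p_c},\qquad \beta(p):=m_p-p\gamma,\qquad g(t):=\gamma t-\mathbb E\log U_t .$$
Then $\gamma\le0$, and $\beta(p)\ge0$ for $p\ge p_c$. The function $g$ is nonnegative, subadditive and locally bounded. Our task is to bound it from above.

Put
$$K_n=e^{-\gamma}Z_{n-1,n},\qquad \bar K=\mathbb EK_n,\qquad K_{m,n}=K_{m+1}\cdots K_n,$$
where $K_{n,n}$ is the identity. By (H), $\bar K(x,y)\asymp\langle y-x\rangle^{-1-a}$.

**Lemma 4.3.** *Let $\psi\ge0$ be a random function, independent of $K_1$, such that $\bar Y:=\delta_0\bar K\psi$ is a.s. positive and finite. Uniformly in $\psi$, in $\mu\in\mathcal P$, in $h>0$ and in $p$ in a compact subset of $\mathbb R$,*
$$\|\mu K_1\psi\|_p\asymp\|\bar Y\|_p,\qquad \mathbb P(\mu K_1\psi\ge ch)\ge c\,\mathbb P(\bar Y\ge h).$$

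*Proof.* We have $\mu\bar K\asymp\delta_0\bar K$. Apply Lemma 4.2 conditionally on $\psi$. ∎

The same proof applies to any fixed $\mu$ in case (A). In case (B), $Y_t$ is within constant factors of the solution with $f\equiv1$, which has the law of $U_t$ by (2.2). So in both cases, for each real $p$,
$$\|Y_t\|_p\asymp\|U_t\|_p,\qquad t\ge1.\tag{4.4}$$
Together with (4.3) and (2.2), this gives, uniformly in $0<p\le1$, $\mu\in\mathcal P$, $n\ge0$ and $k\in\mathbb Z$,
$$\mathbb E|\mu K_{0,n}|^p\le Ce^{\beta(p)n},\qquad \mathbb E\big[(\mathrm{Leb}\,K_{0,n})(I_k)^p\big]\le Ce^{\beta(p)n}.\tag{4.5}$$

For $0<p\le1$ and a nonnegative random kernel $A$ with translation-invariant law, define
$$[A]_p:=\sup_{\mu\in\mathcal P}\ \mathbb E\sum_{k\in\mathbb Z}(\mu A)(I_k)^p .$$
This quantity is monotone and subadditive in $A$. Splitting a deterministic measure $\nu$ into its restrictions to the $I_k$ gives
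$$\mathbb E\sum_k(\nu A)(I_k)^p\le[A]_p\sum_k\nu(I_k)^p.$$
Hence $[AB]_p\le[A]_p[B]_p$ when $A$ and $B$ are independent. In particular, $\mathbb E|\delta_0K_{0,rn}|^p\le[K_{0,n}]_p^r$. Letting $r\to\infty$, we get
$$[K_{0,n}]_p\ge e^{\beta(p)n}.\tag{4.6}$$

The *level* of the $n$-th step of a path is the least integer $j\ge0$ such that
$$\sup_{n-1\le r\le n}|X_r-X_{n-1}|\le2^j.$$
Let $K_n^j$ and $K_n^{\le j}$ be the kernel $K_n$ restricted, as in Section 4.1, to steps of level $j$ and of level at most $j$. Then $K_n=\sum_jK_n^j$. Write $K^{\le j}_{m,n}=K^{\le j}_{m+1}\cdots K^{\le j}_n$. The measure $\delta_xK^{\le j}_{m,n}$ is supported within distance $(n-m)2^j$ of $x$, and it depends only on the noise within that distance.

**Lemma 4.4.** *For all $x$ and almost all $y$,*
$$\mathbb EK_n^j(x,y)\le C\,2^{-j(1+a)}\,1_{\{|y-x|\le2^j\}}.$$

*Proof.* The support property is clear. If $j\le2$ or $|y-x|\ge2^{j-2}$, the bound follows from (H1). Otherwise, stop the path when it first leaves $[x-2^{j-1},x+2^{j-1}]$. It is then at distance at least $2^{j-2}$ from $y$, and the strong Markov property and (H2) give the bound. ∎

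The next lemma shows that (4.6) is sharp up to a polynomial factor, even when $p$ is very close to $p_c$.

**Lemma 4.5.** *Let $p=(1+\epsilon)p_c\le1$ with $\epsilon>0$. For $n\ge1$ and $J\ge0$,*
$$[K_{0,n}]_p\le\frac{Cn^2}{\epsilon}e^{\beta(p)n},\qquad [K_{0,n}-K_{0,n}^{\le J}]_p\le\frac{Cn^2}{\epsilon}\,2^{-\epsilon J}e^{\beta(p)n},$$
*where $C$ does not depend on $\epsilon$.*

*Proof.* Consider the paths whose highest level is $j$ and is attained at step $i$. Their contribution is at most
$$A_{i,j}:=K^{\le j}_{0,i-1}\,K_i^j\,K^{\le j}_{i,n}.\tag{4.7}$$
For $\mu\in\mathcal P$, we have $(\mu A_{i,j})(I_k)=0$ unless $|k|\le n2^j$. Apply Jensen's inequality to the noise of step $i$, and then Lemma 4.4 and (4.5):
$$
\begin{aligned}
\mathbb E\big[(\mu A_{i,j})(I_k)^p\big]&\le C2^{-j(1+a)p}\ \mathbb E|\mu K_{0,i-1}|^p\ \mathbb E\big[(\mathrm{Leb}\,K_{i,n})(I_k)^p\big]\\
&\le C2^{-j(1+\epsilon)}e^{\beta(p)n}.
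\end{aligned}
$$
Thus $[A_{i,j}]_p\le Cn2^{-\epsilon j}e^{\beta(p)n}$. Sum over $i\le n$, and over $j\ge0$ or $j>J$. ∎

### 4.3 A piece of path between two large jumps

Given integers $j_1,\dots,j_T$, call a pair $i<i'$ *visible* if $j_r\le\min(j_i,j_{i'})$ for all $i<r<i'$. Its *length* is $i'-i$.

**Lemma 4.6.** *Let $t\ge2$ be an integer and $T=2t(J+1)+1$. Every sequence $j_1,\dots,j_T$ in $\{0,\dots,J\}$ has a visible pair with length in $]t/2,t]$.*

*Proof.* Let $i_0$ be an index at which the sequence is maximal. By symmetry, we may assume $T-i_0\ge t(J+1)$. As long as $i_m<T$, let $i_{m+1}$ be the last index at which the maximum over $]i_m,T]$ is attained. Each pair $(i_m,i_{m+1})$ is visible, and $j_{i_1}>j_{i_2}>\cdots$. The procedure therefore reaches $T$ in at most $J+1$ steps, so one of these pairs has length at least $t$.

If a visible pair has length greater than $t$, split it at an index where the maximum over its interior is attained. Both parts are visible, and the longer one has length greater than $t/2$. Repeat until the length is at most $t$. ∎

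**Lemma 4.7.** *Let $p$ belong to a compact subset of $]0,1[$, and let $M,t\ge1$. Suppose $V\ge0$, $\mathbb EV\le e^{Mt}$ and $\mathbb EV^p\ge e^{-Mt}$. Then there is $h\le e^{Ct}$ such that*
$$h^p\,\mathbb P(V\ge h)\ge\frac{\mathbb EV^p}{Ct},$$
*where $C$ depends only on $M$ and the compact set.*

*Proof.* Write $\mathbb EV^p=\int_0^\infty ph^p\,\mathbb P(V\ge h)\,dh/h$. Since $\mathbb P(V\ge h)\le\min(1,e^{Mt}/h)$, the range $|\log h|\le C't$ contributes at least half of the integral when $C'$ is large. ∎

**Proposition 4.8.** *For every sufficiently large integer $t$, there is an integer $n\in\,]t/2,t]$ with $g(n)\le C\log t$.*

*Proof.* Set
$$p=(1+1/t)\,p_c,\qquad J=t^2,\qquad T=2t(J+1)+1 .$$
No constant below depends on $t$.

*Step 1: finding the piece.* By (4.6) and Lemma 4.5, for large $t$,
$$[K^{\le J}_{0,T}]_p\ge(1-CT^2t\,2^{-t})\,e^{\beta(p)T}\ge\tfrac12e^{\beta(p)T}.$$
Expand $K_{0,T}^{\le J}$ according to the sequence of levels. By Lemma 4.6,
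$$K^{\le J}_{0,T}\le\sum_{i,i',j,j'}K_{0,i-1}\,B\,K_{i',T},\qquad B:=K_i^j\,K^{\le l}_{i,i'-1}\,K_{i'}^{j'},\quad l:=\min(j,j').$$
The sum is over $1\le i<i'\le T$ with $i'-i\in\,]t/2,t]$, and over $j,j'\le J$. It has at most $t^C$ terms. By Lemma 4.5 and $\beta(p)\ge0$,
$$[K_{0,i-1}]_p\,[K_{i',T}]_p\le t^Ce^{\beta(p)T}.$$
Hence some term satisfies $[B]_p\ge t^{-C}$. Fix it, and put $n=i'-i$.

*Step 2: the spatial scales cancel.* Define
$$V:=2^{-l(1+a)}\,\big|1_{[0,2^l]}\,K^{\le l}_{0,n-1}\big|,$$
where the indicator stands for Lebesgue measure on that interval. We claim that $[B]_p\le Ct\,\mathbb EV^p$.

By Jensen's inequality, we may replace the first and last factors of $B$ by their expectations. Let $\mu\in\mathcal P$. By Lemma 4.4, $\mu\,\mathbb EK_i^j$ has density at most $C2^{-j(1+a)}$, and its support is covered by $3\cdot2^{j-l}$ intervals of length $2^l$.

The middle factor maps Lebesgue measure on one such interval to a measure of mass $2^{l(1+a)}V'$, where $V'$ has the law of $V$. This measure is supported in an interval of length $2t\,2^l$. The last factor turns it into a density bounded by $C2^{(l-j')(1+a)}V'$, whose support meets at most $Ct2^{j'}$ of the $I_k$. Therefore
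$$[B]_p\le Ct\,2^{(j+j'-l)(1-(1+a)p)}\,\mathbb EV^p\le Ct\,\mathbb EV^p .$$

So $\mathbb EV^p\ge t^{-C}$, while $\mathbb EV\le e^{|\gamma|t}$. Lemma 4.7 provides $h\le e^{Ct}$ such that $\theta:=\mathbb P(V\ge h)$ satisfies $h^p\theta\ge t^{-C}$. Since $h^{p-p_c}=h^{p_c/t}\le C$, we obtain
$$h\,\theta^{1+a}=(h^{p_c}\theta)^{1+a}\ge t^{-C}.\tag{4.8}$$

*Step 3: one jump makes the piece typical.* Let $N=\lceil1/\theta\rceil$ and $x_r=3t2^lr$ for $0\le r<N$. The random variables
$$V_r=2^{-l(1+a)}\big|1_{[x_r,x_r+2^l]}K^{\le l}_{1,n}\big|$$
depend on disjoint parts of the noise, so they are independent copies of $V$. With probability at least $1-e^{-1}$, one of them is at least $h$. On all the starting intervals, $\bar K(0,y)\ge c\,(tN2^l)^{-1-a}$. On this event, (4.8) therefore gives
$$|\delta_0\bar KK_{1,n}|\ge c\,(tN)^{-1-a}\,h\ge t^{-C}.$$

Let $\Phi(q)=\log\|U_n\|_q-\gamma n$. The last display and Lemma 4.3 give $\Phi(p_c/2)\ge-C\log t$. By (4.3), $\Phi(p_c)\le0$. Since $\Phi$ is convex,
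$$-g(n)=\Phi(0)\ge2\Phi(p_c/2)-\Phi(p_c)\ge-C\log t.\qquad∎$$

### 4.4 Conclusion

**Lemma 4.9.** *We have $\gamma<0$.*

*Proof.* Choose $1<\kappa<\min(a,2)$ and $p,\zeta\in\,]1/\kappa,1[$. Let $t$ be a large integer and $\ell=t^\zeta$. The proof of (4.6), with intervals of length $\ell$, gives
$$e^{m_pt}\le\sup_\mu\sum_k\mathbb E\big[(\mu Z_{0,t})(\ell I_k)^p\big],\tag{4.9}$$
where $\mu$ ranges over the probability measures on $[0,\ell[$. Let $F$ be the set of paths with $\sup_{r\le t}|X_r-X_0|\le\ell$.

The inequalities of Doob and von Bahr–Esseen give $\mathbf E\sup_{r\le t}|X_r-X_0|^\kappa\le Ct$. So, by Jensen's inequality, the paths outside $F$ contribute to (4.9) at most
$$\sum_k\big(Ct\,(\ell\langle k\rangle)^{-\kappa}\big)^p\le C\,t^{(1-\kappa\zeta)p}.$$

The paths in $F$ contribute at most $3\,\mathbb EY^p$, where $Y=|\mu Z^F_{0,t}|$. Let $\varphi=-(t\ell)^{-1/2}1_{[0,t]\times[-\ell,2\ell]}$, so that $\int\varphi^2=3$. By Hölder's inequality and (4.1),
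$$\mathbb EY^p\le\big(\mathbb E[Y\mathcal E_\varphi]\big)^p\big(\mathbb E\,\mathcal E_\varphi^{-p/(1-p)}\big)^{1-p}\le Ce^{-p\lambda\sqrt{t/\ell}}.$$
Both contributions tend to zero. Hence $m_p<0$, and $\gamma\le m_p/p<0$ because $p>p_c$. ∎

*Proof of Theorem 3.1 (1)–(3).* Let $\Phi(p)=\log\|Y_t\|_p-\gamma t$, with $t\ge1$. By (4.3) and (4.4), $\Phi(0)=-g(t)+O(1)$ and $\Phi(p_c)\le C$. The function $\Phi$ is convex, and $\Phi'(0)=\frac12\operatorname{Var}(\log Y_t)$. Comparing slopes with that of the chord over $[0,p_c]$, we find for $q\ge0$
$$\operatorname{Var}(\log Y_t)\le C(1+g(t)),\qquad \Phi(-q)\ge-C(1+q)(1+g(t)).\tag{4.10}$$
In case (A) these bounds are uniform over $\mu\in\mathcal P$.

Statement (2) now follows from Proposition 4.8. Next, subtracting the integer given by that proposition reduces a large integer by more than half. So every $t\ge2$ is the sum of $O(\log t)$ such integers and a bounded remainder. By subadditivity,
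$$g(t)\le C\log^2t,\tag{4.11}$$
which proves (1).

For (3), apply Markov's inequality with the exponents $p_c$ and $-1$. By the Borel–Cantelli lemma, $\log Y_n=\gamma n+O(\log^2n)$ a.s. along the integers. Since $Y$ is a nonnegative continuous martingale, optional stopping gives, for any $h>0$,
$$\mathbb P\Big(\sup_{[n,n+1]}Y\ge n^2Y_n\Big)\le n^{-2},\qquad \mathbb P\Big(\inf_{[n,n+1]}Y\le h,\ Y_{n+1}\ge n^2h\Big)\le n^{-2}.$$
Take $h=\exp(\gamma n-C\log^2n)$ with $C$ large, and use the Borel–Cantelli lemma again. ∎

## 5 Proofs of Theorems 3.2, 3.3 and 3.1 (4)

By (4.3), (4.4), (4.10) and (4.11), the limit $m_p$ exists for all real $p$, and $m_p=p\gamma$ for $p\le p_c$. Define
$$p_*:=\sup\{p>0:\beta(p)=0\}.$$
On $]0,\infty[$, the function $\beta(p)/p$ is nondecreasing, and it is convex by Lemma 4.2. Also $\beta(1)=-\gamma>0$. Hence $p_c\le p_*<1$, and $\beta$ vanishes on $]0,p_*]$. We shall show that $p_*=p_c$.

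### 5.1 Counting peaks

Put $v_n(k)=(\delta_0\bar KK_{1,n})(I_k)$. By Lemma 4.3, for $0<p\le1$,
$$[K_{0,n}^{\le J}]_p\le C\sum_{|k|\le n2^J}\mathbb E\,v_n(k)^p.\tag{5.1}$$

**Lemma 5.1.** *For each $p\in\,]p_*,1[$, there are integers $s,l$ and a number $\Lambda>1$ such that*
$$\mathbb P\Big(\max_k\,(\mu K^{\le l}_{0,s})(I_k)\ge\Lambda\Big)\ge\Lambda^{-p}\qquad\text{for all }\mu\in\mathcal P .$$

*Proof.* By (4.6) and Lemma 4.5, $[K^{\le J}_{0,s}]_p\ge\frac12e^{\beta(p)s}$ for some $J=O(\log s)$. Since $\beta(p)>0$, (5.1) shows that for large $s$ there is $k$ with $\mathbb Ev_s(k)^p\ge e^{\beta(p)s/2}$. Lemmas 4.7 and 4.3 then provide $h>0$ such that
$$\mathbb P\big((\mu K_{0,s})(I_k)\ge h\big)\ge\frac cs\,e^{\beta(p)s/2}\,h^{-p}\qquad\text{for all }\mu\in\mathcal P.$$
Put $\Lambda=h/2$, and fix $s$ so large that the right side is at least $2\Lambda^{-p}$. This forces $\Lambda>1$. As $l\to\infty$, $\mathbb E|\mu(K_{0,s}-K_{0,s}^{\le l})|\to0$ uniformly in $\mu$. Markov's inequality gives the claim for large $l$. ∎

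Every peak gives the solution a new chance to make the gain of Lemma 5.1. Since $\beta(p_*)=0$, there cannot be many such chances.

**Proposition 5.2.** *Let $\eta>0$. For all sufficiently large integers $R$ and all $h>0$,*
$$\inf_{\mu\in\mathcal P}\ \sum_{n=1}^R\mathbb E\,N_n\le R^\eta h^{-p_*},\qquad\text{where }N_n:=\min\big(3R,\ \#\{k:(\mu K_{0,n})(I_k)\ge h\}\big).$$

*Proof. Step 1: a maximal inequality.* For an integer $M$, let
$$H_M(h)=\inf_{\mu\in\mathcal P}\mathbb P\Big(\max_{1\le n\le M}\max_k\,(\mu K_{0,n})(I_k)\ge h\Big).$$
Start from $\delta_0$. At the first time that some $I_k$ carries mass at least $h$, keep only the mass in that interval and start again. After $r$ repetitions, the strong Markov property and (4.3) give
$$H_M(h)^r\le\mathbb P\Big(\max_{1\le n\le rM}|\delta_0K_{0,n}|\ge h^r\Big)\le rM\,h^{-rp_*}.$$
Letting $r\to\infty$, we obtain
$$H_M(h)\le h^{-p_*}.\tag{5.2}$$

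*Step 2: independent trials.* Fix $p\in\,]p_*,1[$ with $2(1-p_*/p)<\eta$, and take $s,l,\Lambda$ from Lemma 5.1. Let $r$ be the least integer such that $\sigma:=\Lambda^{-rp}\le R^{-2}$. Put $D=rs$ and $w=2D2^l+2$. Both are $O(\log R)$. Applying Lemma 5.1 $r$ times gives
$$\mathbb P\Big(\max_k\,(\nu K_{0,D}^{\le l})(I_k)\ge\Lambda^r\Big)\ge\sigma,\qquad\nu\in\mathcal P.\tag{5.3}$$

Fix $\mu\in\mathcal P$. Choose the residue class $\mathcal T\subset\{1,\dots,R\}$ modulo $D$ that maximizes $\sum_{n\in\mathcal T}\mathbb EN_n$. For $n\in\mathcal T$, choose an $\mathcal F_n$-measurable set $S_n$ of integers $k$ with $(\mu K_{0,n})(I_k)\ge h$. We can arrange that these integers are at mutual distance at least $w$, and that $N_n/w\le\#S_n\le3R$.

For each $k\in S_n$ we run a trial: restrict $\mu K_{0,n}$ to $I_k$, and apply $K^{\le l}_{n,n+D}$. The trial succeeds if some $I_{k'}$ then carries at least $\Lambda^r$ times the starting mass.

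Given $\mathcal F_n$, the trials started at time $n$ are independent, because they use disjoint parts of the noise. By (5.3), each succeeds with conditional probability at least $\sigma$. Using independent auxiliary uniform variables, we discard some successes so that this probability is exactly $\sigma$. These trials end by the time the next ones begin.

Let $\Sigma$ be the number of successes retained. Then
$$\mathbb E\Sigma\ge\frac{\sigma}{Dw}\sum_{n\le R}\mathbb EN_n.$$
Order the trials by time, and then by position. There are at most $3R^2$ of them, and each succeeds with probability $\sigma$ given the preceding outcomes. Hence
$$\mathbb E\Sigma^2\le(1+6R^2\sigma)\,\mathbb E\Sigma\le7\,\mathbb E\Sigma,$$
and so $\mathbb P(\Sigma>0)\ge\mathbb E\Sigma/7$.

A success produces mass at least $h\Lambda^r$ in some $I_{k'}$ by time $R+D$. Taking the infimum over $\mu$ and using (5.2), we get
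$$\inf_\mu\sum_{n\le R}\mathbb EN_n\le7Dw\,\Lambda^{r(p-p_*)}h^{-p_*}\le C(\log R)^2R^{2(1-p_*/p)}h^{-p_*}.\qquad∎$$

**Corollary 5.3.** *Let $\alpha\ge1$, and let $q<p_*$ be sufficiently close to $p_*$. For all large integers $n$, there is an integer $1\le s\le\sqrt n$ such that*
$$[K^{\le J}_{0,s}]_q\le\tfrac12,\qquad\text{where }J=\lceil\alpha\log_2n\rceil.$$

*Proof.* Put $R=\lceil n^{\alpha+1}\rceil$ and $\eta=1/(8\alpha+8)$. Suppose that $2(1-q/p_*)\le\eta$. By Proposition 5.2 and Lemma 4.3,
$$\sum_{s\le R}\sum_{|k|\le R}\mathbb P(v_s(k)\ge h)\le\min\big(3R^2,\ CR^\eta h^{-p_*}\big).$$
Integrating against $qh^{q-1}dh$ gives
$$\sum_{s\le R}\sum_{|k|\le R}\mathbb Ev_s(k)^q\le CR^{2(1-q/p_*)+\eta}\le Cn^{1/4}.$$
For some $s\le\sqrt n$, the inner sum is therefore at most $Cn^{-1/4}$. Since $s2^J\le R$, the claim follows from (5.1). ∎

### 5.2 The intermittency threshold

*Proof of Theorem 3.2.* Suppose that $p_*=(1+2\epsilon)p_c$ with $\epsilon>0$. Apply Corollary 5.3 with $\alpha=\max(1,2/\epsilon)$ and $q\ge(1+\epsilon)p_c$. Since $\beta(q)=0$, (4.6) and Lemma 4.5 give
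$$1\le[K_{0,s}]_q\le\tfrac12+Cs^22^{-\epsilon J}\le\tfrac12+C/n .$$
This is false for large $n$, so $p_*=p_c$.

The convex function $m_p/p$ thus equals $\gamma$ on $]0,p_c]$ and exceeds $\gamma$ on $]p_c,\infty[$. It is therefore strictly increasing on $[p_c,\infty[$. ∎

### 5.3 The peaks

**Lemma 5.4.** *In case (A), for all large $R$,*
$$\sum_{n=1}^R\mathbb E\max_k\pi_n(I_k)\ge cR.$$
*This holds uniformly over $\mu\in\mathcal P$.*

*Proof.* Let $\pi$ be a deterministic probability measure, $\pi^*=\max_k\pi(I_k)$ and $Y=|\pi Z_{0,1}|$. For $n\ge1$, the $n$-th chaos kernel of $Y$ is $\lambda^n$ times
$$(\pi*G(r_1,\cdot))(z_1)\prod_{i=2}^nG(r_i-r_{i-1},z_i-z_{i-1}).$$
This function has integral $1$ in $z$. By (H1), it is bounded by $C^n\pi^*\prod_{i=1}^n(r_i-r_{i-1})^{-b}$. As in Lemma 4.1, it follows that $\operatorname{Var}Y\le C\pi^*$. By Lemma 4.2,
$$\mathbb E\log Y\ge2\Phi_Y(1)-\Phi_Y(2)=-\tfrac12\log(1+\operatorname{Var}Y)\ge-C\pi^*.$$
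Apply this conditionally on $\mathcal F_n$, and sum over $n$:
$$C\sum_{n=1}^R\mathbb E\max_k\pi_n(I_k)\ge\mathbb E\log Y_1-\mathbb E\log Y_{R+1}\ge|\gamma|R-C.\qquad∎$$

*Proof of Theorem 3.3.* Lemma 5.4 gives (3.2). To prove (3.1), we may assume $\mu\in\mathcal P$, since a general $\mu$ is a finite positive combination of translates of such measures.

Consider first an integer time $n$. Put $S=|\mu K_{0,n}|$ and $J=\lceil\alpha\log_2n\rceil$, where $\alpha$ is large. With $A_{i,j}$ as in (4.7),
$$\pi_n(I_k)\le\frac{|\mu K^{\le J}_{0,n}|}{S}+\sum_{j>J}\sum_{i\le n}\frac{(\mu A_{i,j})(I_k)}{S}.\tag{5.4}$$
Each ratio on the right is at most $1$.

*Paths without a long jump.* Take $q$ and $s$ from Corollary 5.3. Cut $[0,n]$ into intervals of length $s$, and use (4.5) on the remainder. This gives $\mathbb E|\mu K_{0,n}^{\le J}|^q\le C2^{-\sqrt n}$. By (4.10) and (4.11), $\mathbb ES^{-q}\le e^{C\log^2n}$. Bound the first ratio in (5.4) by its power $q/2$, and apply the Cauchy–Schwarz inequality. Its expectation is at most
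$$C\,2^{-\sqrt n/2}\,e^{C\log^2n}.\tag{5.5}$$

*Paths with a long jump.* Fix $i$ and $j$. We may assume $|k|\le n2^j$, since otherwise the term vanishes. Let $\mathbb E_i$ denote expectation over the noise of step $i$ only. Put
$$\nu=\mu K_{0,i-1}^{\le j},\qquad\Psi_m=(\mathrm{Leb}\,K^{\le j}_{i,n})(I_m),\qquad\Psi^*_k=\sum_{|m-k|\le2^j}\Psi_m .$$
By Lemma 4.4,
$$\mathbb E_i\big[(\mu A_{i,j})(I_k)\big]\le C2^{-j(1+a)}|\nu|\,\Psi_k.$$
The support of $\nu$, and the starting points that contribute to $\Psi_k^*$, lie within distance $Cn2^j$ of the origin. So (H3) gives
$$\mathbb E_iS\ge c\,(n2^j)^{-1-a}|\nu|\,\Psi_k^*.$$
By Lemma 4.2, $\mathbb E_i[S^{-1}]\le C/\mathbb E_iS$. Bound the ratio by its square root, and use the Cauchy–Schwarz inequality. With the convention $0/0=0$,
$$\mathbb E_i\frac{(\mu A_{i,j})(I_k)}S\le C\Big(n^{1+a}\,\frac{\Psi_k}{\Psi_k^*}\Big)^{1/2}.$$
The sequence $(\Psi_m)$ is stationary, and $\sum_{m=1}^{2^j}\Psi_m/\Psi_m^*\le1$. Hence $\mathbb E[\Psi_k/\Psi_k^*]\le2^{-j}$. The double sum in (5.4) thus has expectation at most $Cn^{(3+a-\alpha)/2}$. Since $\alpha$ is arbitrary, this and (5.5) prove (3.1) along the integers.

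For real $t$, let $n=\lceil t\rceil+1$ and condition on $\mathcal F_t$. By (H3) and Lemma 4.2, with conditional probability at least some $c_0>0$, the mass of $I_k$ at time $n$ is at least $c$ times its mass at time $t$. By Markov's inequality, $Y_n\le2Y_t/c_0$ with conditional probability at least $1-c_0/2$. Therefore $\mathbb E\pi_t(I_k)\le C\,\mathbb E\pi_n(I_k)$. ∎

### 5.4 The logarithmic delay

*Proof of Theorem 3.1 (4).* Suppose the statement is false. By (4.4), there are $0<\theta<\theta'<1+a$ such that $g(n)\le\theta\log n+C$ for all $n\ge1$.

Let $\mu\in\mathcal P$ and $n\le R$. By (4.10), $\log|\mu K_{0,n}|$ has mean at least $-\theta\log R-C$ and variance at most $C\log R$. Hence
$$\mathbb P\big(|\mu K_{0,n}|<R^{-\theta'}\big)\le C/\log R .$$
By Lemma 5.4, there is $c>0$ such that $\sum_{n\le R}\mathbb P(\max_k\pi_n(I_k)\ge c)\ge cR$ for large $R$. So with $h=cR^{-\theta'}$, uniformly in $\mu\in\mathcal P$,
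$$\sum_{n\le R}\mathbb P\Big(\max_k\,(\mu K_{0,n})(I_k)\ge h\Big)\ge\frac{cR}2 .$$
Proposition 5.2, with $p_*=p_c$, now gives $R\le CR^{\eta+\theta'p_c}$ for every $\eta>0$ and all large $R$. This is impossible, because $\theta'p_c<1$. ∎

## 6 Proof of Theorem 3.4

We indicate the order $a\in[3/2,2]$ by a superscript, and use the same noise for all $a$. Ghosal and Lin [18, Theorem 1.1] proved that for the operator $\frac12\partial_x^2$, with $\lambda=1$ and flat initial data, the Lyapunov exponent of order $p$ is $(p^3-p)/24$ for all $p>0$. By scaling and (2.2),
$$m_p^{(2)}:=\lim_{t\to\infty}\frac1t\log\mathbb E\big(U^{(2)}_t\big)^p=\frac{\lambda^4(p^3-p)}{48}.$$
In particular, $3m^{(2)}_{1/3}=-\lambda^4/54$.

**Lemma 6.1.** *Fix $t\ge1$. As $a\uparrow2$, we have $U_t^{(a)}\to U_t^{(2)}$ in $L^2$, and $[Z^{(a)}_{0,t}]_p\to[Z^{(2)}_{0,t}]_p$ for every $p\in\,]1/3,1[$.*

*Proof.* For a Borel set $E$, let $d_n$ be the difference between the $n$-th chaos kernels of $(\delta_0Z^{(a)}_{0,t})(E)$ and $(\delta_0Z^{(2)}_{0,t})(E)$, without the factor $\lambda^n$. Since $G^{(a)}(r,x)\le C_tr^{-2/3}$ for $r\le t$,
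$$|d_n|\le C_t^n\prod_{i=1}^n(r_i-r_{i-1})^{-2/3}.$$
Replacing the factors one at a time shows that
$$\int|d_n|\,dz\le\min\Big(2,\ \sum_{i=0}^n\big\|(G^{(a)}-G^{(2)})(r_{i+1}-r_i,\cdot)\big\|_{L^1}\Big).$$
The right side tends to zero, by Fourier inversion and Scheffé's lemma. By dominated convergence, $(\delta_0Z^{(a)}_{0,t})(E)\to(\delta_0Z^{(2)}_{0,t})(E)$ in $L^2$, uniformly in $E$. By translation invariance, the same holds uniformly with any $\mu\in\mathcal P$ in place of $\delta_0$.

It remains to control the tail of the sum over $k$. The truncation inequality for characteristic functions gives $\mathbf P(|X^{(a)}_t|\ge r)\le Ctr^{-a}$, uniformly in $a$. Symmetric stable densities are unimodal, so $G^{(a)}(t,x)\le Ct|x|^{-1-a}$. By Jensen's inequality, the $k$-th term in $[Z_{0,t}^{(a)}]_p$ is at most $C_t\langle k\rangle^{-(1+a)p}$. Since $p>1/3$, this is summable uniformly for $a$ near $2$. ∎

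**Lemma 6.2.** *For $0<p<1$,*
$$\limsup_{t\to\infty}\frac1t\log[Z^{(2)}_{0,t}]_p\le m_p^{(2)}.$$

*Proof.* We omit the superscript. Let $\psi(y)=|\delta_yZ_{1,t}|$ and $\mu\in\mathcal P$. Use Jensen's inequality, the stationarity of $\psi$ and the Gaussian decay of $\mu*G(1,\cdot)$:
$$\mathbb E|\mu Z_{0,t}|^p\le C\,\mathbb E\Big(\int_{I_0}\psi\Big)^p\le C\,\mathbb E\Big(\int G(1,y)\psi(y)\,dy\Big)^p\le C\,\mathbb EU_t^p .$$
The last step is the Paley–Zygmund inequality, applied conditionally on $\psi$. It uses the bound $\|Z(0,0;1,y)\|_2\le CG(1,y)$, which follows from the explicit second moment formula in [8].

We apply this estimate to each term with $|k|\le t^2$. By Jensen's inequality, the remaining terms contribute at most $Ce^{-ct^3}$. ∎

*Proof of Theorem 3.4.* For $a<2$ we have $p_c>1/3$. By Theorem 3.2 and (4.3),
$$\gamma(a)=3m^{(a)}_{1/3}\ge\frac3t\log\mathbb E\big(U_t^{(a)}\big)^{1/3}.$$
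Let $a\uparrow2$, using Lemma 6.1, and then let $t\to\infty$. This gives $\liminf_{a\uparrow2}\gamma(a)\ge3m^{(2)}_{1/3}$.

Conversely, fix $p\in\,]1/3,1[$. By Theorem 3.2 and (4.6), for every integer $t\ge1$,
$$\gamma(a)\le\frac{m^{(a)}_p}p\le\frac1{pt}\log[Z^{(a)}_{0,t}]_p .$$
Lemmas 6.1 and 6.2 give $\limsup_{a\uparrow2}\gamma(a)\le m_p^{(2)}/p$. Now let $p\downarrow1/3$. ∎
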